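\documentclass[oneside,a4paper]{article}
\usepackage{amsmath,amssymb}

\newcounter{stmt}[section]
\renewcommand{\thestmt}{\thesection.\arabic{stmt}}
\newenvironment{thm}[1]{\par\medskip\refstepcounter{stmt}\noindent\textbf{\thestmt. #1.}\itshape\ }{\par\medskip}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\par\medskip\noindent\textit{#1}}
\newcommand{\qeds}{\hfill$\square$\par\medskip}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\CC{\mathbb C}\def\HH{\mathbb H}
\def\eps{\varepsilon}
\def\ptop{\pi_1^{\rm top}}
\def\pet{\pi_1^{\text{\rm\'et}}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{Taubes' theorem over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

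We prove a $p$-adic version of Taubes' theorem on fundamental groups of compact complex manifolds.
The place of compact complex manifolds is taken by smooth proper rigid analytic spaces, and these carry two fundamental groups.

\begin{thm}{Definition}
Let $X$ be a connected smooth rigid analytic space over a closed subfield of $\CC_p$.
Its \emph{topological fundamental group} $\ptop(X)$ is the fundamental group of the associated Berkovich space.
Its \emph{\'etale fundamental group} $\pet(X)$ is the profinite group that classifies finite \'etale covers of $X$.
\end{thm}

The main result says that both groups can be prescribed.

\begin{thm}{Theorem}\label{thm:main}
Fix a prime $p$.
For every finitely presented group $G$ there is a smooth, proper, geometrically connected rigid analytic space $X$ over $\QQ_p$ such that
\begin{enumerate}
\item[(a)] $\ptop(X_K)\cong G$ for every closed subfield $K\subset\CC_p$;
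\item[(b)] every finite \'etale cover of $X_{\CC_p}$ is a topological covering, so $\pet(X_{\CC_p})$ is the profinite completion of $G$.
\end{enumerate}
Moreover, the dimension of $X$ does not depend on $G$.
\end{thm}

Nothing of this kind holds for projective varieties.
Over $\CC_p$ their \'etale fundamental groups are profinite completions of K\"ahler groups, which are very special \cite{ABCKT}.
Applying the theorem to Higman's group and to a Novikov--Boone group, we get the following.

\begin{thm}{Corollary}
There is a connected smooth proper space over $\CC_p$ with trivial $\pet$ and infinite $\ptop$.
There is also one for which $\ptop$ has unsolvable word problem.
\end{thm}

The dimension in Theorem~\ref{thm:main} is large; our proof gives $24592$.
If an extra factor $\ZZ$ is allowed, it drops considerably.

\begin{thm}{Theorem}\label{thm:eight}
For every finitely presented group $G$ there is a smooth, proper, geometrically connected space $X$ of dimension $8$ over $\QQ_p$ such that $\ptop(X_K)\cong G\times\ZZ$ for every closed subfield $K\subset\CC_p$.
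\end{thm}

In both theorems the group $G$ comes from a telescopic action of Panov and Petrunin.
Let $\Gamma$ be the Coxeter group of the right-angled hyperbolic dodecahedron.
For a subgroup $\Gamma'$, write $\langle\Tor\Gamma'\rangle$ for the subgroup generated by its elements of finite order.

\begin{thm}{Telescopic theorem, \cite{PP}}\label{thm:PP}
Every finitely presented group is isomorphic to $\pi_1(\HH^3/\Gamma')=\Gamma'/\langle\Tor\Gamma'\rangle$ for some subgroup $\Gamma'$ of finite index in $\Gamma$.
\end{thm}

Panov and Petrunin let $\Gamma'$ act on a complex manifold and resolve the singularities of the quotient, which kills the torsion.
This gives their proof of Taubes' theorem \cite{T}.
We keep this plan, but let $\Gamma'$ act by monomial maps on a $p$-adic toric space of infinite type.

\parbf{Remarks.}
The classical examples of topological fundamental groups are free and free abelian groups \cite{Mum1,Mum2}, lattices in $\mathrm{PGL}_n(\QQ_p)$ \cite{Mus}, and the groups of Hopf surfaces \cite{Vos}.
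Petrov and Zavyalov \cite{PZ} recently proved a formality theorem for smooth proper spaces that satisfy the weight-monodromy conjecture, and gave a non-formal example related to the Heisenberg group.
Achinger, H\"ubner, Lara and Stix \cite{AHLS} proved finiteness theorems for tame fundamental groups of rigid spaces.
Arbitrary groups were obtained by Kapovich and Koll\'ar \cite{KK} for singular projective varieties and for links of singularities; see also \cite{Kap}, where telescopic actions are used.
We know of no earlier result of this type for spaces that are both smooth and proper.

Several tools are borrowed.
Section~\ref{sec:spaces} is a variation on Mumford's construction \cite{Mum2}.
The spaces in Theorem~\ref{thm:eight} are $p$-adic relatives of the complex manifolds of Inoue \cite{In} and Sankaran \cite{San}.
Section~\ref{sec:stable} uses the convex function of Kempf and Ness \cite{KN}, combining the torus quotients of \cite{Mee} with domains of discontinuity in spin representations \cite{GW}.
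The gluing in Section~\ref{sec:action} is modeled on the grafting of projective structures \cite{Gol}.

\parbf{Outline of the proof.}
In Section~\ref{sec:spaces} we turn an integral affine orbifold with a suitable boundary at infinity into a smooth proper space with the same topological fundamental group.
Theorem~\ref{thm:eight} follows at once.

In Section~\ref{sec:stable} we construct domains $\Omega(\eps)$ on which $\Gamma\times\ZZ^{12}$ acts properly and cocompactly.
They depend on a parameter $\eps$, and domains with different parameters agree along certain hyperplanes.

In Section~\ref{sec:action} we cut these domains along the hyperplanes and glue them in a new way.
The resulting space has many involutions with fixed points, and they kill the factor $\ZZ^{12}$.
This proves part (a) of Theorem~\ref{thm:main}.
Part (b) is proved in Section~\ref{sec:etale}.

\section{Motivation}

A smooth proper space with a semistable model retracts onto a finite complex \cite{B99}, so its topological fundamental group is finitely presented.
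Taubes' theorem suggests the converse question, which Theorem~\ref{thm:main} answers.

\begin{thm}{Question}
Is every finitely presented group the fundamental group of a smooth proper $p$-adic analytic space?
\end{thm}

The twistor space of a Riemannian manifold has no evident $p$-adic counterpart.
But real geometry does enter $p$-adic geometry at one point.
If $T=\mathbb G_m^n$, then the valuations of the coordinates, normalized by $\val p=1$, give a proper map
$$\val\colon T^{\rm an}\to\RR^n.$$
This map is a homotopy equivalence and commutes with $\GL_n(\ZZ)$.
So we can place hyperbolic space in $\RR^n$ as a cone of timelike vectors.

The quotient of such a cone by $\Gamma$ is not compact in the radial direction.
One repairs this by also dividing by a unit of a real quadratic field, and this is the source of the factor $\ZZ$ in Theorem~\ref{thm:eight}.
Most of our work goes into removing that factor.

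\section{From affine actions to analytic spaces}\label{sec:spaces}

Set $W=\RR^n$ and
$$\bar W=\bigl((W\times[0,\infty))\setminus\{0\}\bigr)/\RR_+ .$$
We write the points of this closed hemisphere as $[x:h]$ and identify $x\in W$ with $[x:1]$.

\begin{thm}{Definition}\label{def:affine}
An \emph{affine action} of dimension $n$ is a properly discontinuous cocompact action of a virtually torsion-free group $\Delta$ on a Hausdorff space $\bar M$, together with a homomorphism $\rho\colon\Delta\to\GL_n(\ZZ)$ and a $\rho$-equivariant local homeomorphism $\dev\colon\bar M\to\bar W$.
We require that $M=\dev^{-1}(W)$ is connected, and set $\partial M=\bar M\setminus M$.
\end{thm}

The map $\dev$ is not assumed to be injective.

\begin{thm}{Proposition}\label{prop:space}
For any affine action of dimension $n$ there is a smooth, proper, geometrically connected space $X$ of dimension $n$ over $\QQ_p$ such that $\ptop(X_K)\cong\pi_1(M/\Delta)$ for every closed subfield $K\subset\CC_p$.
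\end{thm}

We use three known results.
\begin{enumerate}
\item[(A)] The generic fiber of a proper formal scheme over $\ZZ_p$ is a proper rigid space \cite{Lu}.
\item[(B)] A reduced proper rigid space over $\QQ_p$ can be made smooth by a sequence of blow-ups that does not change its smooth locus \cite{Te}.
\item[(C)] Let $X$ be a connected smooth space over a closed subfield of $\CC_p$, and let $Z\subset X$ be a nowhere dense closed analytic subset.
Then topological coverings of $X\setminus Z$ extend uniquely to $X$, and $\ptop(X\setminus Z)\cong\ptop(X)$; see \cite[III.1.1]{An}, which relies on \cite{B99}.
\end{enumerate}

\parit{Proof.}
Dividing by the finite kernel, we may assume that the action is effective.
Fix a torsion-free normal subgroup $\Delta_0$ of finite index in $\Delta$.

\parit{Step 1: a triangulation.}
By a \emph{polytope} in $\bar M$ we mean a set that $\dev$ maps homeomorphically onto the image of a strictly convex rational polyhedral cone of dimension $n+1$.
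Cover $\bar M$ by a locally finite $\Delta$-invariant family of polytopes.
Take them so small that the union of all polytopes meeting a given one is mapped injectively by $\dev$ and is disjoint from its other $\Delta_0$-translates.

Cut each polytope into relatively open cells by the hyperplane $h=0$ and by the hyperplanes of the facets of all polytopes that meet it.
All points of such a cell belong to the same polytopes.
For each $u\in\bar M$, intersect the cells that contain $u$, taking one cell from each polytope containing $u$.
These intersections form an invariant partition of $\bar M$ into relatively open convex rational cells, and the closure of each cell is a union of cells.

Choose a rational point in each cell equivariantly and pass to the barycentric subdivision.
After further equivariant subdivision \cite{AW}, we get a $\Delta$-invariant triangulation of $\bar M$ in which $\partial M$ is a subcomplex and the cone over each simplex is unimodular.

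\parit{Step 2: the space.}
For a simplex $\sigma$, let $\sigma^\vee$ be the monoid of integral linear functions on $W\times\RR$ that are nonnegative on the cone over $\dev\sigma$.
It contains $h$; denote the corresponding monomial by $t$.
Let $\mathfrak U_\sigma$ be the $p$-adic completion of $\operatorname{Spec}\ZZ_p[\sigma^\vee]/(t-p)$.
It is empty if $\sigma\subset\partial M$.
The faces of $\sigma$ give open subsets of $\mathfrak U_\sigma$.
Gluing along them, we obtain a formal scheme $\mathfrak U$ with an action of $\Delta$.
In the same way, the finite complex $\bar M/\Delta_0$ gives the formal scheme $\mathfrak U/\Delta_0$.

The special fiber of $\mathfrak U/\Delta_0$ is a finite union of closed toric varieties, one for each vertex of $M/\Delta_0$.
Their fans are the stars of these vertices, which are complete since $\dev$ is a local homeomorphism.
So $\mathfrak U/\Delta_0$ is proper, and by (A) so is its generic fiber $X_0$.

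Let $U$ be the generic fiber of $\mathfrak U$.
The generic fiber of $\mathfrak U_\sigma$ is an affinoid domain in the smooth toric variety of the cone over $\sigma\cap\partial M$, and it meets the torus in $\val^{-1}(\dev\sigma\cap W)$.
Hence $U$ is smooth.
It is the disjoint union of
$$U^T=M\times_W T^{\rm an}$$
and the \emph{toric boundary}.
The latter is a locally finite union of smooth complete toric varieties, one for each vertex of $\partial M$.
We denote the projection $U^T\to M$ by $\val$ as well.

Each point of the Berkovich space $X_0$ has an affinoid neighborhood that is invariant under its stabilizer in $\Delta/\Delta_0$ and disjoint from its other translates.
So the quotient $X_1=U/\Delta$ of $X_0$ exists, and it is reduced and proper.
Let $X\to X_1$ be a resolution provided by (B).

\parit{Step 3: the fundamental group.}
Extend the scalars to $K$.
Remove from $U$ the toric boundary and the fixed analytic subspaces of all nontrivial elements of $\Delta$; call the rest $U^\circ$.
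The quotient $X^\circ=U^\circ/\Delta$ is smooth, and it is a dense Zariski open subset of $X$.
By (C) it suffices to show that $X^\circ$ is homotopy equivalent to $M/\Delta$.

Recall Berkovich's retraction of the torus \cite{B90,B99}.
For a Laurent polynomial $F$, expand
$$F\bigl(z_1(1+w_1),\dots,z_n(1+w_n)\bigr)=\sum_\nu F_\nu(z)\,w^\nu.$$
For $z\in T^{\rm an}$ and $0\le r\le1$, define $z_r\in T^{\rm an}$ by $|F(z_r)|=\max_\nu|F_\nu(z)|\,r^{|\nu|}$.
This is a strong deformation retraction of $T^{\rm an}$ onto a section of $\val$.
It preserves $\val$ and commutes with $\GL_n(\ZZ)$.
For $r>0$ no nonzero Laurent polynomial vanishes at $z_r$.
Therefore it induces a $\Delta$-equivariant deformation retraction of $U^\circ$ onto a copy of $M$.
\qeds

To compute $\pi_1(M/\Delta)$ we use Armstrong's theorem \cite{Ar}.
Let $\Delta_{\rm fix}$ be the subgroup generated by the elements that have a fixed point in $M$.
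If $M$ is simply connected, the theorem says that $\pi_1(M/\Delta)\cong\Delta/\Delta_{\rm fix}$.
Applying it to the universal cover of $M$, we get in general an exact sequence
\begin{equation}\label{eq:armstrong}
\pi_1(M)\to\pi_1(M/\Delta)\to\Delta/\Delta_{\rm fix}\to1 .
\end{equation}

From now on $\varphi=\frac{1+\sqrt5}2$ and $\lambda=\varphi^2$.
The Galois conjugate of the unit $\lambda$ is $\lambda^{-1}$.

\parit{Proof of Theorem~\ref{thm:eight}.}
The products of distinct unit normals to the faces of the right-angled dodecahedron are $0$, $-\varphi$ and $-\varphi^2$.
So the normals generate a $\Gamma$-invariant $\ZZ[\varphi]$-module of rank $4$.
Viewed as $\ZZ^8$, it is a lattice in $W=\RR^{3,1}\oplus\RR^4$.
The second summand is the Galois conjugate of the first, and its form is positive definite.
The unit $\lambda$ acts by $(x^+,x^-)\mapsto(\lambda x^+,\lambda^{-1}x^-)$.

Let $\bar M\subset\bar W$ consist of the points $[x^+,x^-:h]$ such that $x^+$ is timelike and future directed, and $(x^-,h)\ne0$.
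Denote the Lorentzian length by $\|\cdot\|$.
The map
$$[x^+,x^-:h]\mapsto\Bigl(\frac{x^+}{\|x^+\|},\ \log\frac{\|x^+\|}{\sqrt{|x^-|^2+h^2}}\Bigr)\in\HH^3\times\RR$$
is proper and $\Gamma$-equivariant.
The unit $\lambda$ keeps the first component and increases the second by an amount between $\log\lambda$ and $2\log\lambda$.
So $\Delta=\Gamma'\times\langle\lambda\rangle$ acts properly and cocompactly on $\bar M$.

The set $M$ is convex, and $\Delta_{\rm fix}=\langle\Tor\Gamma'\rangle$.
It remains to apply Theorem~\ref{thm:PP} and Proposition~\ref{prop:space}.
\qeds

\section{Stable points}\label{sec:stable}

We first need an integral representation of $\Gamma$ in which no vector keeps a constant length along a geodesic.

\begin{thm}{Lemma}\label{lem:rep}
There is a properly discontinuous isometric action of $\Gamma$ on $\HH^6$ with a nonempty closed convex invariant set $C$ such that $C/\Gamma$ is compact.
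There is also a representation of $\Gamma$ on $V_\ZZ=\ZZ^{2048}$, and an equivariant continuous family of Euclidean norms $|\cdot|_q$, $q\in\HH^6$, on $V=V_\ZZ\otimes\RR$, with the following properties.
\begin{enumerate}
\item[(a)] For each geodesic $q(\tau)$ of speed $2$ there is a splitting $V=V'\oplus V''$ such that
$$|v'+v''|^2_{q(\tau)}=e^{2\tau}|v'|^2_{q(0)}+e^{-2\tau}|v''|^2_{q(0)}.$$
\item[(b)] Let $V^\circ$ be the set of vectors for which $v'\neq0$ for every geodesic.
Then $V\setminus V^\circ$ is a closed semialgebraic cone of codimension at least $3$.
\item[(c)] Every element of finite order in $\Gamma$ fixes a vector in $V^\circ$.
\end{enumerate}
\end{thm}

\parit{Proof.}
Consider the symmetric matrix indexed by the faces of the dodecahedron, with entries $1$ on the diagonal, $0$ for adjacent faces, $-\frac52$ for opposite faces, and $-\frac32$ for the remaining pairs.
Its eigenvalues are $-9$, $\frac{7+3\sqrt5}2$, $\frac{7-3\sqrt5}2$ and $0$, with multiplicities $1$, $3$, $3$ and $5$.
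By Vinberg's theorem \cite{Vin} it is the Gram matrix of a polyhedron in $\HH^6$, and the reflections in its facets generate a discrete group isomorphic to $\Gamma$.
This group is word hyperbolic and no two facets are asymptotic, so it is convex cocompact \cite{DH}.
This gives $C$.

The unit normals $n_F$ generate a lattice $N\subset\RR^{6,1}$ on which the quadratic form takes integer values.
Its Clifford algebra $\Cl(N)$ has rank $2^7$, and $n_F^2=1$.
Let $\Cl(\ZZ^4)$ be generated by anticommuting elements $c_1,\dots,c_4$ with $c_j^2=1$.
Color the faces in four colors so that adjacent faces have different colors, and let $j(F)$ be the color of $F$.
Set $V_\ZZ=\Cl(N)\otimes\Cl(\ZZ^4)$, and let the reflection in $F$ act by left multiplication by $n_F\otimes c_{j(F)}$.
These operators are involutions, and they commute for adjacent faces.
So they define a representation of $\Gamma$.

Choose an orthonormal basis $o,u_1,\dots,u_6$ of $\RR^{4+2,1}$ with $o\in\HH^6$.
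Declare the monomials in this basis and in the $c_j$ to be orthonormal in $V$.
The group generated by the unit spacelike vectors in $\Cl(N)\otimes\RR$ is a double cover of the isometry group of $\HH^6$.
The stabilizer of $o$ in this group acts orthogonally, so we can set $|v|_{g\cdot o}=|g^{-1}v|$.
The $c_j$ preserve all these norms, and hence the family is $\Gamma$-equivariant.

For a unit vector $u\perp o$, left multiplication by $uo$ is a symmetric involution of trace zero.
The elements $\exp(\tau\cdot uo)$ translate along a geodesic through $o$ with speed $2$.
This proves (a).

Norms at points a bounded distance apart are comparable, so $V''$ depends only on the forward end of the geodesic.
Thus $V\setminus V^\circ$ is the union over $u\in\mathbb S^5$ of the eigenspaces $\ker(uo-1)$, each of dimension $1024$.
This proves (b).

A nontrivial element $\gamma$ of finite order is an involution, conjugate to a product of reflections in pairwise adjacent faces.
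So it maps $\Cl(N)\otimes1$ to $\Cl(N)\otimes c$ for a monomial $c\ne1$.
The vector $1\otimes1+\gamma(1\otimes1)$ is fixed by $\gamma$.
Its component in $\Cl(N)\otimes1$ is $1\otimes1$, which is not an eigenvector of any $uo$.
This proves (c).
\qeds

\parbf{The vector space.}
Let $I=\{-3,-2,\dots,3\}$.
Call the indices $\pm2,\pm3$ \emph{thin} and the indices $0,\pm1$ \emph{thick}.
The \emph{block} with index $i$ is the lattice $\ZZ[\varphi]$ if $i$ is thin, and $V_\ZZ\otimes\ZZ[\varphi]$ if $i$ is thick.
The two real embeddings of $\ZZ[\varphi]$ give coordinates $x_i^+$ and $x_i^-$ on the real span of the block.
They take values in $\RR$ for thin $i$ and in $V$ for thick $i$.

Let $W_1$ be the real span of the sum of the seven blocks, and set $W=W_1\oplus W_1$.
We call the two summands \emph{halves}.
Thus $W$ has $16$ thin and $12$ thick coordinates, and $\dim W=16+12\cdot2048=24592$.

The group $\Gamma$ acts on all thick coordinates at once.
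The group
$$A_1=\Bigl\{\,a\in\RR^I:\sum a_i=0\,\Bigr\}$$
acts on $W_1$ by $x_i^\pm\mapsto e^{\pm a_i}x_i^\pm$.
It acts by integer matrices if all $a_i$ lie in $\ZZ\cdot\log\lambda$.
Set $A=A_1\oplus A_1$.

\parbf{Stability.}
A pair of vectors in $\RR^I$ defines a linear function $\eps(a)=\sum\eps_ia_i$ on $A$.
Here and below, sums over $i$ run over both halves.
Given $[x:h]\in\bar W$, consider the function
$$f(q,a)=\log\Bigl(h^2+\sum_{i,\pm}e^{\pm2a_i}|x_i^\pm|_q^2\Bigr)-2\eps(a)$$
on $C\times A$; for thin coordinates $|\cdot|_q$ is the absolute value.
It is defined up to an additive constant.
Call the point \emph{stable} if $f$ tends to $+\infty$ at infinity, and denote the set of stable points by $\Omega(\eps)$.
This set is invariant under $\Gamma\times A$.

Assign to the coordinates the following linear functions on $A\times\RR$, called \emph{weights}.
The coordinate $h$ has weight $0$.
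A thin coordinate $x_i^\pm$ has weight $\pm a_i$.
A thick coordinate $x_i^\pm$ has the two weights $\pm a_i+\tau$ and $\pm a_i-\tau$.
By Lemma~\ref{lem:rep}(a), over a geodesic $q(\tau)$ we have
\begin{equation}\label{eq:flat}
f=\log\sum_w c_w\,e^{2w(a,\tau)}-2\eps(a),
\end{equation}
where $w$ runs over the weights and $c_w\ge0$.
In particular, $f$ is convex.

Let $J$ be a set of thin coordinates, and let $\bar W_J\subset\bar W$ be the set where they vanish.
Say that $\eps$ is \emph{$J$-singular} if it lies in the convex hull of a set of weights which belong to coordinates outside $J$ and lie in one affine hyperplane.
Otherwise $\eps$ is \emph{$J$-regular}.

\begin{thm}{Lemma}\label{lem:KN}
The set $\Omega(\eps)$ is open.
\begin{enumerate}
\item[(a)] If $\eps$ is $\varnothing$-regular, then $\Gamma'\times L$ acts properly and cocompactly on $\Omega(\eps)$, for any subgroup $\Gamma'$ of finite index in $\Gamma$ and any lattice $L\subset A$.
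\item[(b)] If the segment from $\eps$ to $\eps'$ consists of $J$-regular points, then $\Omega(\eps)\cap\bar W_J=\Omega(\eps')\cap\bar W_J$.
\end{enumerate}
\end{thm}

\parit{Proof.}
A convex function on $C\times A$ tends to $+\infty$ if and only if its values on some metric sphere exceed its value at the center.
So stability is an open condition on the point and on $\eps$.
Moreover, the minimum points of $f$ stay in a bounded set when the point ranges over a compact subset of $\Omega(\eps)$.
Since minimum points move equivariantly, the action in (a) is proper.

Next we show the following.

\parit{$(*)$ If $\eps$ is $J$-regular, a point lies in $\bar W_J$, and $f$ attains its minimum, then the point is stable.}
\medskip

Otherwise, by convexity, $f$ equals its minimum along a ray in $C\times A$.
Suppose first that the ray projects to a ray in $C$.
Write $f$ in the form \eqref{eq:flat} over the geodesic that contains this projection.
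At an interior point of the ray the differential of \eqref{eq:flat} vanishes, so $\eps$ is a convex combination of the weights with $c_w>0$.
Since $f$ is constant along the ray, all these weights take the same value on its direction.
So $\eps$ is $J$-singular, a contradiction.

If the ray projects to a point $q$, apply the same argument to $\{q\}\times A$.
Then replace each function $\pm a_i$ with thick $i$ by the average of the two weights $\pm a_i+\tau$ and $\pm a_i-\tau$.
Again $\eps$ is $J$-singular, and $(*)$ is proved.

Let $B\subset C\times A$ be a compact set whose translates by $\Gamma'\times L$ cover $C\times A$.
The points of $\bar W$ for which $f$ has a minimum point in $B$ form a compact set.
By $(*)$ it lies in $\Omega(\eps)$, and it meets every orbit in $\Omega(\eps)$.
This proves (a).

For (b), fix $y\in\bar W_J$.
The parameters on the segment for which $y$ is stable form an open set; let us show that it is closed.
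Suppose that $y\in\Omega(\eps_k)$ and $\eps_k\to\eps_\infty$.
Choose $g_k\in\Gamma\times A$ so that the function of $g_ky$ and $\eps_k$ has a minimum point in $B$.
Passing to a subsequence, assume that $g_ky\to y_\infty$.
The function of $y_\infty$ and $\eps_\infty$ attains its minimum, so $y_\infty\in\Omega(\eps_\infty)$ by $(*)$.
Since $\Omega(\eps_\infty)$ is open and invariant, it contains $y$.
\qeds

\parbf{Regular parameters.}
For $e\in\RR^I$ and $i\in I$, call the numbers
$$\pm(e_{-1}-e_i)\pm(e_0-e_i)\pm(e_1-e_i)$$
the \emph{$i$-sums} of $e$.
Given $\eps$ and $J$, we consider three types of halves.
\begin{itemize}
\item In a \emph{free} half, the seven entries of $\eps$ are distinct. Here the $i$-sums for all $i$ are \emph{relevant}.
\item In a \emph{top} half, $x_3^+\in J$ and $\eps_3$ exceeds the other six entries. Here only the $3$-sums are relevant.
\item In a \emph{bottom} half, $x_{-3}^-\in J$ and $\eps_{-3}$ is less than the other six entries. Here only the $(-3)$-sums are relevant.
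\end{itemize}

\begin{thm}{Lemma}\label{lem:walls}
Suppose that $\eps$ is sufficiently small and that each half has one of these three types.
If $\eps$ is $J$-singular, then a relevant sum of the first half and a relevant sum of the second half add up to zero.
\end{thm}

\parit{Proof.}
Let $\eps$ lie in the convex hull of a set $\Xi$ of weights as in the definition.
There are only finitely many such hulls and $\eps$ is small, so this hull contains $0$.
Hence the hyperplane passes through $0$, and all weights in $\Xi$ vanish at some nonzero $(a,\tau)\in A\times\RR$.
In particular $\eps(a)=0$.

Call an index \emph{used} if $\Xi$ contains a weight of $x_i^+$ or $x_i^-$.
For a used index we have $a_i=0$ if it is thin and $a_i=\pm\tau$ if it is thick.

The convex combination expresses $\eps$ as a linear combination of the functions $a_i$.
In each half the coefficients must be $\eps_i-t$, for a number $t$ that depends only on the half.
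An unused index has $\eps_i=t$, so a free half has at most one unused index.
In a top half the weight $+a_3$ is not available, so $t\ge\eps_3$ and only the index $3$ can be unused.
Likewise, in a bottom half only $-3$ can be unused.

If $\tau=0$, then in each half at most one $a_i$ is nonzero.
Since $\sum a_i=0$ in each half, we get $a=0$, a contradiction.
So we may assume that $\tau=1$.
Three numbers $\pm1$ cannot add up to zero, so each half has exactly one unused index $j$, and $t=\eps_j$.
The contribution $\sum(\eps_i-\eps_j)a_i$ of this half to $\eps(a)$ is a $j$-sum.
\qeds

The thin coordinates of one half form a vector in $\RR^8$.
Call such a vector \emph{admissible} if there are no thin indices $i>j$ with $x_i^+=x_j^-=0$.

\begin{thm}{Lemma}\label{lem:thin}
Suppose that $\eps$ is sufficiently small and that in each half $\eps_i$ strictly increases with $i$.
If $[x:h]$ is stable, then the thin parts of both halves are admissible.
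Conversely, if they are admissible and all thick coordinates lie in $V^\circ$, then $[x:h]$ is stable.
\end{thm}

\parit{Proof.}
If $x_i^+=x_j^-=0$ and $i>j$, then $f\to-\infty$ along the ray in $A$ on which $a_i=-a_j$ increases and the other entries vanish.

For the converse it suffices to show that $f\to+\infty$ along every ray.
Let $(a,\tau)\ne0$ be the direction of the ray, with $\tau\ge0$.
Let $m$ be the largest value at $(a,\tau)$ of a weight with $c_w>0$ in \eqref{eq:flat}.
We need to show that $m>\eps(a)$.

For thick $i$ we have $m\ge|a_i|+\tau$; in particular $m\ge0$.
By admissibility, in each half there is a number $t$ between $\eps_{-3}$ and $\eps_3$ such that $x_i^+\ne0$ if $\eps_i>t$, and $x_i^-\ne0$ if $\eps_i<t$.
Hence $(\eps_i-t)a_i\le m|\eps_i-t|$ for every $i$, and
$$\eps(a)=\sum(\eps_i-t)a_i\le m\sum|\eps_i-t|\le m/2.$$
This is enough if $m>0$.

If $m=0$, then $\tau=0$, $a\ne0$, and all terms $(\eps_i-t)a_i$ are nonpositive.
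In some half $a$ has at least two nonzero entries, and $\eps_i=t$ holds for at most one of them.
So $\eps(a)<0$.
\qeds

\section{A telescopic affine action}\label{sec:action}

In this section we prove Theorem~\ref{thm:main}(a).
By Theorem~\ref{thm:PP} and Proposition~\ref{prop:space}, it follows from the next statement.

\begin{thm}{Proposition}\label{prop:action}
There is an affine action of a group $\Gamma\times\Phi$ on a space $\bar M$ such that
$$\pi_1\bigl(M/(\Gamma'\times\Phi)\bigr)\cong\Gamma'/\langle\Tor\Gamma'\rangle$$
for every subgroup $\Gamma'$ of finite index in $\Gamma$.
\end{thm}

\parbf{Step 1: Rooms and doors.}
Let $P\subset\RR^8$ be the set of admissible vectors with $x_3^+\ge0$ and $x_{-3}^-\ge0$.
It is a manifold with boundary.
Its interior is given by
$$x_3^+>0,\qquad x_{-3}^->0,\qquad (x_2^+,x_{-2}^-)\ne(0,0).$$
So $P$ is homotopy equivalent to the circle $\ell$ on which $(x_2^+)^2+(x_{-2}^-)^2=1$ and the other six coordinates equal $1$.

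Define an involution $s$ of $W_1$ by $(sx)_i^\pm=x_{-i}^\mp$.
It is integral, since swapping $x^+$ and $x^-$ is Galois conjugation.
It preserves $P$ and acts on $\ell$ as a reflection.

The boundary of $P$ has eight components, all convex; we call them \emph{doors}.
The four \emph{top doors} are given by $x_3^+=0$, $x_{-3}^->0$, and a choice of signs for the nonzero coordinates $x_2^-$ and $x_{-2}^-$.
The four \emph{bottom doors} are their images under $s$.

For a top door $D$, let $\kappa_D$ be the involution of $W_1$ that changes the sign of block $3$ and swaps two other blocks according to the table.
$$\begin{array}{c|c}
\text{signs of }(x_2^-,x_{-2}^-)\text{ on }D&\text{swapped blocks}\\ \hline
(+,+)\text{ or }(-,+)&-2\text{ and }-3\\
(-,-)&2\text{ and }-2\\
(+,-)&0\text{ and }1
\end{array}$$
For the bottom doors set $\kappa_{sD}=s\kappa_Ds$.
Each $\kappa_D$ preserves $D$ and swaps its two sides.
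Since $D$ is convex, $\kappa_D$ has a fixed point in $D$.

All these involutions commute with $\Gamma$ and normalize $A_1$.
The $\kappa_D$ act on $A_1$ by transpositions, and $(sa)_i=-a_{-i}$.
They act on the parameters in $\RR^I$ by the same formulas.

Let $\Theta_0$ be the free product of eight groups of order two, with generators $\kappa_D$.
Set $\Theta=\Theta_0\rtimes\langle s\rangle$; this group acts on $W_1$ through a finite quotient.
Glue copies of $P$ along doors in the pattern of a tree:
$$Y=(\Theta_0\times P)/\!\sim,\qquad (\theta\kappa_D,x)\sim(\theta,\kappa_Dx)\ \text{ for }x\in D.$$
Then $Y$ is a manifold, and $(\theta,x)\mapsto\theta x$ is a local homeomorphism $Y\to\RR^8$.
The linear actions of $A_1\rtimes\Theta$ and of the dilations lift to $Y$.
The group $\Theta$ acts transitively on the copies of $P$, and the stabilizer of $P$ is $\langle s\rangle$.
Since the doors are convex, $\pi_1(Y)$ is generated by conjugates of the loops $\theta\ell$.

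Now put back the thick coordinates, the second half, and $h$.
Set
$$E=\bigl(Y\times Y\times V^{12}\times[0,\infty)\bigr)/\RR_+ .$$
This is a Hausdorff space with an action of $(\Gamma\times A)\rtimes(\Theta\times\Theta)$ and an equivariant local homeomorphism $\dev\colon E\to\bar W$.
Let $R\subset E$ be the part over $P\times P$.
We identify $R$ with its image in $\bar W$ and call its translates \emph{rooms}.
The rooms form a locally finite closed cover of $E$.

Define homomorphisms $\alpha,\beta\colon\Theta\to\ZZ/2$ by
$$\alpha(s)=\beta(\kappa_D)=1,\qquad\alpha(\kappa_D)=\beta(s)=0,$$
and set
$$\Lambda=\{\,(\theta_1,\theta_2):\alpha(\theta_1)=\beta(\theta_2),\ \alpha(\theta_2)=\beta(\theta_1)\,\}.$$
On a coset $\theta\langle s\rangle$ the function $\beta$ is constant and $\alpha$ takes both values.
Hence $\Lambda$ acts simply transitively on the rooms.
The involutions
\begin{equation}\label{eq:gens}
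(\kappa_D,s)\quad\text{and}\quad(s,\kappa_D)
\end{equation}
lie in $\Lambda$ and move $R$ to its sixteen neighbors across doors.
Therefore they generate $\Lambda$.

\parbf{Step 2: Gluing the stable points.}
Let $e^0=(-3,-2,\dots,3)\in\RR^I$; it is fixed by $s$.
Set
$$\eps=\delta\cdot\bigl(e,\tfrac1{100}e'\bigr),$$
where the entries of $e$ and $e'$ differ from those of $e^0$ by less than $10^{-4}$, and $\delta>0$ is small enough for Lemmas \ref{lem:walls} and \ref{lem:thin}.
Every $i$-sum is a nonzero linear function.
So by Lemma~\ref{lem:walls} we can choose $e$ and $e'$ so that $\eps$ is $\varnothing$-regular.
Set
$$Q=R\cap\Omega(\eps),\qquad\bar M=\bigcup_{g\in\Lambda}gQ\subset E.$$

\begin{thm}{Claim}\label{claim:match}
For every $g\in\Lambda$ we have $Q\cap gR=R\cap gQ$.
\end{thm}

\parit{Proof.}
Assume that $g=(\theta_1,\theta_2)\ne1$ and $y\in R\cap gR$.
Since $g\Omega(\eps)=\Omega(g\eps)$, we have to show that $y\in\Omega(\eps)$ if and only if $y\in\Omega(g\eps)$.

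For each $k=1,2$, either $\theta_k\in\langle s\rangle$, or $\theta_k\in\kappa_D\langle s\rangle$ and the $k$-th thin part of $y$ lies in the door $D$.
The second case occurs at least once, because $gR\ne R$.
Let $J$ consist of the coordinates that define these doors.
By Lemma~\ref{lem:KN}(b), it suffices to check that the segment from $\eps$ to $g\eps$ is $J$-regular.

Write a point of the segment as $\delta\cdot(\tilde e_1,\frac1{100}\tilde e_2)$.
In the first case $\tilde e_k$ is within $10^{-4}$ of $e^0$.
So this half is free, and its sums are within $10^{-3}$ of integers and have absolute value less than $12$.

In the second case suppose that $D$ is a top door; bottom doors are treated in the same way.
Then $\tilde e_k$ is within $10^{-4}$ of the segment from $e^0$ to $\kappa_De^0$.
On this segment the entry with index $3$ equals $3$, the other entries are at most $2$, and the absolute values of the thick entries add up to at most $2$.
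So we have a top half, and its relevant sums have absolute value between $0.9$ and $12$.

Let $F_1$ and $F_2$ be relevant sums of $\tilde e_1$ and $\tilde e_2$.
If the first half is not free, then $|F_1|>0.9>|F_2|/100$.
If it is free, then the second half is not.
So $0.009<|F_2|/100<0.12$, while $F_1$ is within $0.001$ of an integer.
In both cases $F_1+F_2/100\ne0$, and Lemma~\ref{lem:walls} applies.
\qeds

By the claim, $\bar M\cap gR=gQ$ for every $g\in\Lambda$.
Each $gQ$ is open in $gR$, and the rooms form a locally finite closed cover.
So $\bar M$ is open in $E$.
It is invariant under $(\Gamma\times A)\rtimes\Lambda$.

By Lemma~\ref{lem:thin} and $\Lambda$-invariance, $\bar M$ contains all points $[x:h]$ with $h\ge0$ and $x$ in the cone
$$M^\circ=Y\times Y\times(V^\circ)^{12}.$$
So $M$ is an open subset of $Y\times Y\times V^{12}$ that contains $M^\circ$.
By Lemma~\ref{lem:rep}(b), the set $V^\circ$ is simply connected, $M$ is connected, and $\pi_1(M^\circ)\to\pi_1(M)$ is onto.

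Let $L_1\subset A_1$ be $\log\lambda$ times the lattice
$$\Bigl\{\,a\in\ZZ^I:\sum a_i=0,\ \ a_{-1}+a_0+a_1\text{ is even}\,\Bigr\}.$$
It is $\Theta$-invariant.
Set
$$L=L_1\oplus L_1,\qquad\Phi=L\rtimes\Lambda,\qquad\Delta=\Gamma'\times\Phi.$$
The group $\Delta$ acts on $W$ by integer matrices.
It is virtually torsion-free, since $\Gamma$ and $\Theta$ are.

By Lemma~\ref{lem:thin}, $Q$ is cut out of $\Omega(\eps)$ by four closed inequalities.
So by Lemma~\ref{lem:KN}(a), the group $\Gamma'\times L$ acts properly and cocompactly on $Q$.
This group is the stabilizer of $R$ in $\Delta$.
The sets $gQ$ form a locally finite closed cover of $\bar M$, so $\Delta$ acts properly and cocompactly on $\bar M$.
We have constructed an affine action.

\parbf{Step 3: The fundamental group.}
Let us show that
\begin{equation}\label{eq:fix}
\Delta_{\rm fix}=\langle\Tor\Gamma'\rangle\times\Phi .
\end{equation}
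An element with a fixed point has finite order, which gives the inclusion from left to right.
If $\gamma\in\Gamma'$ has finite order, it fixes some $v\in V^\circ$ by Lemma~\ref{lem:rep}(c).
Then $\gamma$ fixes any point of $M^\circ$ whose thick coordinates all equal $v$.

The involutions \eqref{eq:gens} also have fixed points in $M^\circ$.
To get one, take a fixed point of $\kappa_D$ in $D$ and a fixed point of $s$ in $\ell$, and let all thick coordinates equal the same vector of $V^\circ$.
So $\Lambda\subset\Delta_{\rm fix}$.

Let $g$ be one of these involutions, and suppose that $g$ sends $b\in L$ to $-b$.
Then $bg$ is conjugate to $g$ by the element $b/2\in A$, which acts on $M$.
So $bg$ has a fixed point, and $b\in\Delta_{\rm fix}$.

Denote by $b_i$ the standard basis of $\RR^I$ multiplied by $\log\lambda$.
The $\kappa_D$ reverse the vectors
$$b_{-3}-b_{-2},\qquad b_{-2}-b_2,\qquad b_2-b_3,\qquad b_{-1}-b_0,\qquad b_0-b_1,$$
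and $s$ reverses $b_{-3}+b_3-2b_0$.
These six vectors generate $L_1$.
Each of $\kappa_D$ and $s$ occurs in \eqref{eq:gens} in either half.
So $L\subset\Delta_{\rm fix}$, and \eqref{eq:fix} is proved.

By \eqref{eq:armstrong}, it remains to show that every loop in $M^\circ$ becomes contractible in $M/\Delta$.
The group $\pi_1(M^\circ)$ is generated by conjugates of the loops $\theta\ell$ in the two factors $Y$.
Moving such a loop by $\Lambda$, we may assume that it is $\ell$, say in the first factor.
By a free homotopy we can arrange that its second thin part is a fixed point of some $\kappa_D$ in $D$, and that all its thick coordinates equal the same vector of $V^\circ$.
Now $(s,\kappa_D)$ acts on the loop as a reflection.
So the image of the loop in $M/\Delta$ factors through an interval.

Thus $\pi_1(M/\Delta)\cong\Delta/\Delta_{\rm fix}\cong\Gamma'/\langle\Tor\Gamma'\rangle$, and Proposition~\ref{prop:action} is proved.
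\qeds

\section{\'Etale covers}\label{sec:etale}

In this section we prove Theorem~\ref{thm:main}(b).
We apply Proposition~\ref{prop:space} to the action from Section~\ref{sec:action}, keep the notation of both proofs, and work over $\CC_p$.

A finite \'etale cover \emph{splits} at a point of a Berkovich space if all points above it have the same completed residue field as the point itself.
We need two more known results.
\begin{enumerate}
\item[(D)] If a finite \'etale cover splits at a point, then it is trivial over a neighborhood of that point \cite[3.4.1]{B93}.
\item[(E)] On a smooth space over $\CC_p$, restriction of finite \'etale covers to a dense Zariski open subset is fully faithful.
It is an equivalence if the complement has codimension at least two \cite{Han}.
\end{enumerate}

Let $X'\to X$ be a finite \'etale cover.
By (C) and (E), it suffices to show that $X'$ is a topological covering over $X^\circ$.

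The map $U^\circ\to X$ is meromorphic on the smooth space $U$, since $X\to X_1$ is a sequence of blow-ups.
So it extends to the complement of a closed analytic subset of codimension at least two.
By (E), the pullback of $X'$ extends to a finite \'etale cover $U'\to U$ with an action of $\Delta$.

\parit{Step 1: $U'$ splits at every point.}
The toric boundary is a union of smooth complete toric varieties.
These have no nontrivial finite \'etale covers, so $U'$ splits along the toric boundary.
By (D), the points where $U'$ does not split form a closed subset of $U$.
It lies in $U^T$ and is compact modulo $\Delta$.
Its image $Z\subset M$ under $\val$ is therefore closed in $\bar M$.
We have to show that $Z$ is empty, and we use a form of Bochner's tube theorem.

\parit{$(**)$ Let $O\subset M$ be an open set that $\dev$ maps homeomorphically onto a convex set.
Then the convex hull of any embedded polygonal arc in $O\setminus Z$ is disjoint from $Z$.}
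\medskip

Indeed, let $O'\subset O\setminus Z$ be a contractible open neighborhood of the arc, and let $O''$ be its convex hull.
Over $\val^{-1}(O')$ the cover $U'$ is a topological covering of a contractible space, so it is trivial.
An analytic function on $\val^{-1}(O')$ is given by a single Laurent series, since $O'$ is connected.
This series converges over $O''$.
So $\val^{-1}(O')$ and $\val^{-1}(O'')$ have the same analytic functions.
The second space is quasi-Stein, so a section of a finite cover of it is the same as a homomorphism between the algebras of global functions \cite{Ki}.
Hence all sections over $O'$ extend over $O''$, which proves $(**)$.

Let $S\subset W$ be the set where two thin coordinates vanish or some thick coordinate lies outside $V^\circ$.
It is a closed semialgebraic cone of codimension two.
Take $u\in M$ whose image $x=\dev u$ is not in $S$.
For generic $w\in W$, the plane spanned by $x$ and $w$ meets $S$ only at the origin.

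The semicircle from $w$ through $x$ to $-w$ in this plane lifts to a path in $M^\circ$ through $u$.
Indeed, it crosses the hyperplanes of the thin coordinates finitely many times, one at a time.
So whenever it leaves a copy of $P$, it does so through a door.
Since $M^\circ$ is a cone, the half-plane $\{\,cx+tw:c\ge1,\ t\in\RR\,\}$ lifts to a half-plane $H\subset M$ through $u$.
The closure of $H$ in $\bar M$ is compact, because $\bar M$ contains the points at infinity of $M^\circ$.

It follows that $H\cap Z$ is compact.
So for large $t$ the points $u\pm tw$ can be joined by a polygonal arc in $H\setminus Z$.
The convex hull of this arc is a compact subset of $H$, and it has a neighborhood $O$ as in $(**)$.
Hence $u\notin Z$.

Thus $Z\subset\dev^{-1}(S)$.
Since $S$ has codimension two, every point of $M$ lies in the convex hull of a small arc that avoids $\dev^{-1}(S)$.
By $(**)$, the set $Z$ is empty.

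\parit{Step 2: descent.}
By Step 1, over $U^T$ the cover $U'$ is the pullback of a finite covering $M'\to M$, and $\Delta$ acts on $M'$.
We claim that an element $g\in\Delta$ that fixes $u\in M$ acts trivially on the fiber $M'_u$.
If so, then $M'/\Delta\to M/\Delta$ is a covering, and over $X^\circ$ the cover $X'$ is its pullback.
This will finish the proof.

Moving $u$ along the fixed set of $g$, we may assume that $\dev u$ is rational.
Choose a compatible system of roots of $p$.
The point of the torus with coordinates $p^{(\dev u)_j}$ then gives a $\CC_p$-point $z\in U^T$ over $u$ that is fixed by $g$.
In logarithmic coordinates near $z$ the stabilizer of $z$ acts linearly, and $U\setminus U^\circ$ is a finite union of proper linear subspaces.

Let $m$ be the order of $g$, and let $\zeta$ be a primitive $m$-th root of unity.
Diagonalize $g$, and write its eigenvalues as $\zeta^{k_1},\dots,\zeta^{k_n}$ with distinct positive integers $k_j$.
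The curve $c(t)=(t^{k_1},\dots,t^{k_n})$ satisfies $c(\zeta t)=g\,c(t)$ and lies in no proper linear subspace.
So $c$ maps a small punctured disc to $U^\circ$.

The resulting map of the punctured disc to $X$ depends only on $t^m$.
It extends over the puncture, since $X\to X_1$ is a sequence of blow-ups.
By (D), the cover $X'$ is trivial near the image of the center.
Hence, over a smaller disc, $c^*U'$ is a disjoint union of sections, each invariant under $g$.
At $t=0$ this says that $g$ acts trivially on $U'_z=M'_u$.
\qeds

\section{Comments}

\parbf{Why there are two halves.}
The involutions $\kappa_D$ preserve the function $a_{-1}+a_0+a_1$ on $A_1$, so by themselves they leave a factor $\ZZ$ alive.
The involution $s$ changes the sign of this function.
But a parameter fixed by $s$ has a vanishing $0$-sum, so with only one half we could not rule out that it is singular.
In $\Lambda$, the involution $s$ in one half comes with a $\kappa_D$ in the other.
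On the door $D$ the relevant sums stay away from zero, and this restores regularity.

\parbf{Dimension.}
We made no attempt to keep the representation $V$ small.
Complex threefolds already realize all finitely presented groups, and we do not know whether smooth proper $p$-adic threefolds do.

\parbf{Projective varieties.}
Part (b) of Theorem~\ref{thm:main} cannot hold for smooth projective varieties.
For part (a) our method gives no information.
It would be interesting to know which groups appear as $\ptop(X)$ for a smooth projective variety $X$ over $\CC_p$.

\end{document}
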